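\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\phi}{\varphi}

\title{New lower and upper bounds for the local independence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Hajnal asked how small the independence number of an $n$-vertex graph can be if every $7$ of its vertices include $3$ independent ones. They placed the exponent between $1/3$ and $1/2$ and conjectured that both values can be improved. Buci\'c and Sudakov proved the first conjecture with a lower bound of $n^{5/12-o(1)}$.

We raise the lower bound to $n^{8/19-o(1)}$. The same argument improves their general theorem, on graphs in which every $m$ vertices include $r$ independent ones, whenever $k=\lceil m/(r-1)\rceil\ge4$: the exponent $1/(k-3/2)$ becomes $1/(k-13/8)$.

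We also prove the second conjecture of Erd\H{o}s and Hajnal, by constructing examples with independence number at most $n^{1/2-c}$ for an absolute constant $c>0$.
\end{abstract}

\section{Introduction}

This paper concerns graphs which have independent sets everywhere. Write $\alpha_m(G)\ge r$ if every set of $m$ vertices of $G$ includes an independent set of size $r$, and let $f(n,m,r)$ be the least independence number of an $n$-vertex graph with this property. The problem of estimating $f(n,m,r)$ for fixed $m$ and $r$ goes back to Erd\H{o}s and Hajnal \cite{E} and to Linial and Rabinovich \cite{LR}. For $r=2$ it is the off-diagonal Ramsey problem, where Brada\v{c} \cite{B} recently showed that $f(n,k,2)=n^{1/(k-1)+o(1)}$. For $r\ge3$ a whole family of subgraphs is forbidden and much less is known.

Let $k=\lceil \frac m{r-1}\rceil$. Linial and Rabinovich \cite{LR} and Alon and Sudakov \cite{AS} proved that $f(n,m,r)=\Omega(n^{1/(k-1)})$ by passing to a large $K_k$-free subgraph. By Brada\v{c}'s theorem, $K_k$-freeness alone cannot give a better exponent. Buci\'c and Sudakov \cite{BS} made use of a second forbidden graph and obtained $\Omega(n^{1/(k-3/2)})$ when $m\le(k-\frac12)(r-1)$. As far as we know, this is still the best general bound. Our first result improves it for every $k\ge4$.

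\begin{thm}\label{thm:general}
If $k=\lceil \frac m{r-1}\rceil\ge4$ and $m\le(k-\frac12)(r-1)$, then every $n$-vertex graph $G$ with $\alpha_m(G)\ge r$ has
$$\alpha(G)\ge n^{\frac1{k-13/8}-o(1)}.$$
\end{thm}

The smallest case, $(m,r)=(7,3)$, was singled out by Erd\H{o}s and Hajnal \cite{E}. They noted that the exponent of $f(n,7,3)$ lies between $1/3$ and $1/2$, and conjectured that it is strictly larger than the former and strictly smaller than the latter. Buci\'c and Sudakov settled the first conjecture, and by an argument specific to this case they reached $n^{5/12-o(1)}$. Theorem~\ref{thm:general} with $k=4$ goes past this bound as well.

\begin{thm}\label{thm:lower}
Every $n$-vertex graph $G$ with $\alpha_7(G)\ge3$ has $\alpha(G)\ge n^{8/19-o(1)}$.
\end{thm}

In the other direction, the exponent $1/2$ is attained by triangle-free graphs, and no triangle-free graph does better. The $2$-density method of \cite{BS} also stops at $1/2$. Buci\'c and Sudakov \cite[Question 4.2]{BS} asked whether $n^{1/2-o(1)}$ is in fact the truth. We show that it is not, which proves the second conjecture of Erd\H{o}s and Hajnal.

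\begin{thm}\label{thm:upper}
Let $c=10^{-5}$. For every large $n$ there is an $n$-vertex graph $G$ with $\alpha_7(G)\ge3$ and $\alpha(G)\le n^{1/2-c}$.
\end{thm}

We have not optimised $c$. Our graphs avoid the Moser spindle $H_7$, which is formed by two copies of $K_4$ minus an edge, with missing edges $vw$ and $vw'$ and sharing only $v$, together with the edge $ww'$. So the Ramsey number $R(H_7,K_t)$ is at least $t^{2+c}$ for large $t$, although $H_7$ has $2$-density $2$.

Our lower bound builds on \cite{BS}. From there we take the forbidden graphs, the use of expansion of independent sets inside neighbourhoods, and the counting of copies of $K_4$ minus an edge through common neighbourhoods of pairs and triples. The main new point is to work in the common neighbourhood of a single clique, and to choose its expanding part by maximising a potential. This gives a stronger form of expansion and at the same time spreads the paths of length two evenly.

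Our construction overlays two random blow-ups. This idea is due to Hefty, Horn, King and Pfender \cite{HHKP}, and Campos, Jenssen, Michelen, Pfender and Sahasrabudhe \cite{CJMPS} used it to obtain polynomial gains for odd cycles. In the triangle-free setting the independence number is at least the maximum degree, which prevents a polynomial gain. We get around this by building each layer from copies of a geometric graph, whose triangles destroy the large independent sets in neighbourhoods without creating an $H_7$. Planting small graphs on the edges of a hypergraph is a familiar device, see e.g.\ \cite{DR,MV}.

\textbf{Organisation.} Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:lower}, is proved in Section~\ref{sec:lower}. Section~\ref{sec:upper}, which can be read separately, contains the proof of Theorem~\ref{thm:upper}. Section~\ref{sec:conc} collects open problems.

\textbf{Notation.} For a set $U$ of vertices, $\alpha(U)$ is the independence number of $G[U]$. Logarithms are natural. We use three standard facts (see \cite{ASp}). A $K_j$-free graph $G$ has $O_j(\alpha(G)^{j-1})$ vertices. A triangle-free graph $G$ has $\alpha(G)\ge\sqrt{|G|/2}$. Every graph satisfies the Caro--Wei inequality $\sum_v 1/(1+d(v))\le\alpha(G)$.

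\section{Finding large independent sets}\label{sec:lower}

Fix $k\ge4$ and $0<\delta<1/8$, let $\alpha$ be a large integer, and put
$$x=\alpha^{3/8+\delta},\qquad n_i=(4\alpha)^{k-3-i}\lceil x\alpha\log^2\alpha\rceil\quad(0\le i\le k-3).$$
In this section $A\lesssim B$ means $A\le(\log\alpha)^{O(1)}B$, and implied constants may depend on $k$ and $\delta$.

\begin{thm}\label{thm:core}
For large $\alpha$ there is no $K_k$-free graph $G$ on $n_0$ vertices with $\alpha_{2k-1}(G)\ge3$ and $\alpha(G)\le\alpha$.
\end{thm}

Let us first see why this is enough.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $G$ have $n$ vertices, $\alpha_{2k-1}(G)\ge3$ and $\alpha(G)=\alpha$. If $G$ contains a $K_k$, then the other vertices span no $K_{k-1}$, so $n=O(\alpha^{k-2})$. Otherwise $\alpha\to\infty$ with $n$, and Theorem~\ref{thm:core} gives $n<n_0=\alpha^{k-13/8+\delta+o(1)}$. As $\delta$ is arbitrary, $f(n,2k-1,3)\ge n^{1/(k-13/8)-o(1)}$. For $m\le(k-\frac12)(r-1)$, Lemma 2.1 of \cite{BS} states that
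$$f(n,m,r)\ge\min\{f(n-m,2k-1,3),\,f(n-m,k-1,2)\},$$
and the second term is $\Omega(n^{1/(k-2)})$.
\end{proof}

For the rest of the section, $G$ is a counterexample to Theorem~\ref{thm:core}.

\subsection{Spines and expansion}

A \emph{spine} is a clique of size $k-2$, and its \emph{tips} are the common neighbours of its vertices. The tips of a spine form an independent set, as $G$ is $K_k$-free. Let $F(v)$ consist of $v$ and all $w$ such that some $k$ pairwise disjoint spines have both $v$ and $w$ as tips. A spine with tip $v$ is \emph{$\lambda$-wild for $v$} if at least $\lambda$ of its tips lie outside $F(v)$. The local condition enters only through the next lemma, whose first part is the key observation of \cite{BS}.

\begin{lem}\label{lem:spines}
Let $v$ be a vertex and $\lambda>0$.
\begin{enumerate}[label=\alph*),nosep]
\item If $Q,Q'$ are disjoint spines with common tip $v$, then no tip of $Q$ is adjacent to a tip of $Q'$.
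\item $|F(v)|\le\alpha$.
\item Some set of at most $k^2\alpha/\lambda$ vertices meets every spine which is $\lambda$-wild for $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that tips $w$ of $Q$ and $w'$ of $Q'$ are adjacent. Neither is adjacent to $v$, so both lie outside $Q\cup Q'\cup\{v\}$. The $2k-1$ vertices of $Q\cup Q'\cup\{v,w,w'\}$ have no independent triple: without $v$ they are covered by two cliques, and the two non-neighbours of $v$ are adjacent. This proves a).

Given $w,w'\in F(v)\setminus\{v\}$, take a spine $Q$ with tips $v,w$. One of the $k$ disjoint spines with tips $v,w'$ misses $Q$. So $F(v)$ is independent by a), which gives b).

For c), take a maximal family of disjoint $\lambda$-wild spines, say $\ell$ of them. Their tips outside $F(v)$ form an independent set by a), and each such tip belongs to fewer than $k$ of them. Hence $\ell\lambda\le k\alpha$, and the union of the family is the required set.
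\end{proof}

Let $L$ be a vertex set spanning no triangle. For $v\in L$ define
$$B_\lambda(v)=\{b\in N(v)\cap L:\ b\text{ has at least }\lambda/2\text{ neighbours in }L\setminus F(v)\}.$$
Call a set $U$ \emph{$\lambda$-robust} if $\alpha(U\setminus W)\ge\alpha(U)-|W|/\lambda$ for every $W\subseteq U$.

\begin{lem}\label{lem:expand}
Let $\lambda\ge6$ and let $U\subseteq L$ be $\lambda$-robust. Then all degrees in $G[U]$ are at least $\lambda-1$, and every $v\in L$ satisfies
$$\alpha\ge|F(v)\cap U|\ge\tfrac\lambda3\,\big|(N(v)\cap U)\setminus B_\lambda(v)\big|.$$
\end{lem}

\begin{proof}
Deleting an independent set $T\subseteq U$ and all its neighbours lowers $\alpha(U)$ by at least $|T|$. So $T$ has at least $(\lambda-1)|T|$ neighbours in $U$. Singletons give the first statement. For the second take $T=(N(v)\cap U)\setminus B_\lambda(v)$, which is independent as $L$ spans no triangle. At most $\lambda|T|/2$ of its neighbours in $U$ lie outside $F(v)$, and $\lambda-1-\lambda/2\ge\lambda/3$.
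\end{proof}

We now choose the part of $L$ in which to expand. Put $L_0=L$ if $k=4$, and $L_0=L\setminus\bigcup_{v\in L}B_x(v)$ if $k\ge5$. For $U\subseteq L_0$ let $S(U)=\sum_{b\in L}|N(b)\cap U|^2$. The \emph{core} of $L$ is a fixed set $U\subseteq L_0$ maximising
$$|U|-x\,\alpha(U)-x\alpha\log(1+S(U)).$$
For this $U$ write $t(b)=|N(b)\cap U|$ and $S=S(U)=\sum_{b\in L}t(b)^2$. Since $S(\cdot)$ is monotone, comparing $U$ with its subsets shows that $U$ is $x$-robust. Comparing it with $L_0$ gives
\begin{equation}\label{eq:size}
|U|\ge|L_0|-O(x\alpha\log\alpha).
\end{equation}
Deleting $w\in U$ lowers $S$ by at least $\sigma=\sum_{b\in N(w)\cap L}t(b)$, and so lowers $\log(1+S)$ by at least $\sigma/(1+S)$. Therefore
\begin{equation}\label{eq:spread}
\sum_{b\in N(w)\cap L}t(b)\le\frac{1+S}{x\alpha}\qquad\text{for every }w\in U.
\end{equation}

Call $v\in L$ \emph{heavy in $L$} if $t(v)>6\alpha/x$. For $k\ge5$ there are no heavy vertices, by Lemma~\ref{lem:expand} and the choice of $L_0$. For $k=4$ we need the following estimate, which plays the role of the grid lemma in \cite{BS}.

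\begin{lem}\label{lem:heavy}
Let $k=4$ and let $U_a$ denote the core of $N(a)$. For a vertex $v$, let $A$ be the set of $a\in N(v)$ such that $v$ is heavy in $N(a)$. Then $\sum_{a\in A}|N(v)\cap U_a|^2\le(48\alpha)^2$.
\end{lem}

\begin{proof}
For $a\in A$ put $T_a=N(v)\cap U_a$, an independent set. Call a pair $(b,w)$ \emph{popular} if $b$ is adjacent to $v$ and $w$, and $v,b,w$ have at least three common neighbours. Let $W_a$ be the set of $w\in U_a$ such that $(b,w)$ is popular for some $b\in T_a$.

We claim that $W_a$ is independent. Take $w,w'\in W_a$ with corresponding $b,b'\in T_a$. If $b=b'$, then $w,w'$ are tips of the spine $ab$. Otherwise choose a common neighbour $z\ne b'$ of $v,b,w$ and a common neighbour $z'\notin\{b,z\}$ of $v,b',w'$, and apply Lemma~\ref{lem:spines}~a) to the spines $bz$ and $b'z'$.

Thus $|F(v)\cup W_a\cup T_a|\le3\alpha$. By robustness, $U_a$ has an independent set $I_a$ avoiding these three sets, with $|I_a|\ge\alpha(U_a)-3\alpha/x\ge\alpha(U_a)-|T_a|/2$. The bipartite graph $G[T_a\cup I_a]$ has independence number at most $\alpha(U_a)$. By K\H{o}nig's theorem it has a matching of size $\mu_a\ge|T_a|/2$. For each edge $bw$ of this matching, with $b\in T_a$, record the triple $(a,b,w)$. Then $ab$ is a spine with tips $v$ and $w$.

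Let $c_b$ be the number of recorded triples with second entry $b$. The vector $(\mu_a)_{a\in A}$ is a sum over $b$ of $0/1$-vectors with $c_b$ ones, so the triangle inequality gives
\begin{equation}\label{eq:mink}
\Big(\sum_{a\in A}\mu_a^2\Big)^{1/2}\le\sum_b\sqrt{c_b}.
\end{equation}
No recorded triple has $(b,w)$ popular, so the triples with second entry $b$ have at least $c_b/2$ distinct third entries. These lie in $N(b)$, which spans no triangle. We can therefore keep at least $\sqrt{c_b}/2$ of these triples whose third entries are distinct and independent. Do this for every $b$. By taking a random bipartition of $N(v)$, we can then retain at least a quarter of the kept triples so that no vertex occurs both as a first and as a second entry.

If two retained triples agree in the first or second entry, then their third entries are distinct and non-adjacent by construction. Any other two have disjoint spines, so their third entries are equal or non-adjacent by Lemma~\ref{lem:spines}~a). Third entries lie outside $F(v)$, so each occurs at most three times. Hence $\alpha\ge\frac1{24}\sum_b\sqrt{c_b}$, and \eqref{eq:mink} completes the proof.
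\end{proof}

\subsection{Passing to one neighbourhood}

For vertices $v,w_1,\dots,w_j\in L$, not necessarily distinct, let $c(v,w_1,\dots,w_j)$ be their number of common neighbours in $L$. Define
$$\Phi_j=\sum_{v\in L}\ \sum_{w_1,\dots,w_j\in F(v)\cap L}\frac1{1+c(v,w_1,\dots,w_j)}.$$

\begin{lem}\label{lem:link}
There is a set $L$ of at least $x\alpha\log^2\alpha$ vertices, spanning no triangle, such that
\begin{enumerate}[label=\alph*),nosep]
\item $\Phi_1\lesssim\alpha^2$ and $\Phi_2\lesssim\alpha^3$;
\item $\sum_{v\in L}|B_\lambda(v)|\lesssim\alpha^2/(\lambda x^{k-4})$ for every $\lambda\ge2$;
\item $\sum_{v\text{ heavy}}t(v)^2\lesssim\alpha^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_0=V(G)$. For $i=1,\dots,k-3$ choose $a_i$ uniformly among the vertices of $V_{i-1}$ with at least $n_i$ neighbours in $V_{i-1}$. If $i<k-3$, let $V_i$ consist of exactly $n_i$ of these neighbours. If $i=k-3$, let $L$ consist of all of them. By the Caro--Wei inequality at most $\alpha n_i=n_{i-1}/4$ vertices are ineligible in step $i$, so each vertex is chosen with conditional probability at most $2/n_{i-1}$. The set $L$ is large enough, and it spans no triangle because it is completely joined to a $K_{k-3}$.

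For a), condition on $V_{k-4}$. It contains at most $n_{k-4}\alpha^j$ tuples $(v,w_1,\dots,w_j)$ with all $w_i\in F(v)$. Fix one, and let $Z$ be its common neighbourhood in $V_{k-4}$. The tuple lies in $L$ exactly when $a_{k-3}\in Z$, and then $c(v,w_1,\dots,w_j)$ is the degree of $a_{k-3}$ in $G[Z]$. By the Caro--Wei inequality for $G[Z]$, its expected contribution to $\Phi_j$ is at most $2\alpha/n_{k-4}$. So $\mathbb E\Phi_j\le2\alpha^{j+1}$.

For b), note that if $b\in B_\lambda(v)$, then the spine $\{a_1,\dots,a_{k-3},b\}$ is $\lambda/2$-wild for $v$. A clique of size $i$ has $O(\alpha^{k-i-1})$ common neighbours. Choosing $v$, then a vertex of the set from Lemma~\ref{lem:spines}~c), and then the rest of the spine, we see that there are $O\big(n_0\frac\alpha\lambda\alpha^{\binom{k-2}2}\big)$ such sequences $(v,a_1,\dots,a_{k-3},b)$. As $n_i\ge x\alpha^{k-2-i}$, any given $(a_1,\dots,a_{k-3})$ is chosen with probability at most
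$$\prod_{i=0}^{k-4}\frac2{n_i}=O\Big(n_0^{-1}x^{-(k-4)}\alpha^{1-\binom{k-2}2}\Big).$$
So the sum in b) has expectation $O(\alpha^2/(\lambda x^{k-4}))$. It is decreasing in $\lambda$ and vanishes for $\lambda>2\alpha$, so we only need to control $O(\log\alpha)$ powers of two.

The sum in c) is empty for $k\ge5$. For $k=4$ its expectation is at most $\frac2{n_0}\cdot n_0(48\alpha)^2$, by Lemma~\ref{lem:heavy}. Markov's inequality, applied to all these $O(\log\alpha)$ random variables, gives the required $L$.
\end{proof}

\subsection{Counting pairs and triples}

The bound on $\Phi_1$ will force $S$ to be large. This produces many triples counted by $\Phi_2$, which must then have many common neighbours. We reach a contradiction by bounding the number of these common neighbours in two different ways.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Take $L$ from Lemma~\ref{lem:link} and let $U$ be its core. We refer to the three parts of that lemma as a), b) and c). If $k\ge5$, then $|L\setminus L_0|\lesssim\alpha^2/x^2$ by b). Since $x^3\ge\alpha^{9/8}$, inequality \eqref{eq:size} gives $|U|\ge x\alpha$ for every $k$.

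\textbf{First step: pairs.} Let $Y_1=\sum_{v\in U}|F(v)\cap U|$. By Lemma~\ref{lem:expand} and b),
$$Y_1\ge\frac x3\Big((x-1)|U|-\sum_{v\in L}|B_x(v)|\Big)\gtrsim x^3\alpha.$$
The sum of $c(v,w)$ over all $v,w\in U$ equals $S$, so Cauchy--Schwarz gives $Y_1^2\le\Phi_1(Y_1+S)$. By a) we have $\Phi_1=o(Y_1)$, and hence
\begin{equation}\label{eq:S}
S\gtrsim Y_1^2/\alpha^2\gtrsim x^6=\alpha^{8\delta}\cdot\alpha^3/x^2.
\end{equation}

\textbf{Second step: triples.} Heavy vertices contribute $\lesssim\alpha^2$ to $S=\sum_v t(v)^2$. Non-heavy vertices with $|B_x(v)|>t(v)/2$ contribute at most $\frac{12\alpha}x\sum_v|B_x(v)|\lesssim\alpha^3/x^2$. Both contributions are $o(S)$ by \eqref{eq:S}. Splitting the other vertices dyadically and using Lemma~\ref{lem:expand}, we find $\tau\ge1$ and a set $V'\subseteq L$ of size $\Delta$ such that
$$S\lesssim\Delta\tau^2\le S,\qquad\text{and}\qquad \tau\le t(v)<2\tau,\quad|F(v)\cap U|\ge x\tau/6\quad\text{for all }v\in V'.$$
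Put $\lambda=\Delta/(2\alpha)$ and let $V''\subseteq V'$ maximise $|V''|-\lambda\alpha(V'')$. Then $V''$ is $\lambda$-robust and $|V''|\ge\Delta/2$. For each $v\in V''$ fix a set $F_v\subseteq F(v)\cap U$ of size $\lceil x\tau/6\rceil$, and let
$$Y_2=\sum_{v\in V''}|F_v|^2,\qquad P=\sum_{v\in V''}\sum_{w,w'\in F_v}c(v,w,w').$$
We have $Y_2\gtrsim x^2S\gtrsim\alpha^{3+8\delta}$, so $\Phi_2=o(Y_2)$. Cauchy--Schwarz gives $Y_2^2\le\Phi_2(Y_2+P)$, whence
\begin{equation}\label{eq:Plow}
P\gtrsim x^4S^2/\alpha^3\gtrsim\alpha^{3+16\delta}.
\end{equation}

\textbf{Third step: two upper bounds.} For $w\in U$, the sum of $c(v,w,w')$ over $w'\in U$ is at most the left side of \eqref{eq:spread}. Therefore
\begin{equation}\label{eq:P1}
P\le\Delta\cdot x\tau\cdot\frac{1+S}{x\alpha}\lesssim\frac{\Delta\tau S}\alpha.
\end{equation}
We also have $P\le\sum_{b\in L}|N(b)\cap V''|\,t(b)^2$, where $|N(b)\cap V''|\le\alpha$ as $L$ spans no triangle. If $\lambda<6$, this gives $P\le6\alpha S/\lambda$. If $\lambda\ge6$, then Lemma~\ref{lem:expand} applied to $V''$ gives $|N(b)\cap V''|\le3\alpha/\lambda+|B_\lambda(b)|$. Using this for non-heavy $b$, together with b), c) and \eqref{eq:S}, we get
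$$P\lesssim\alpha\cdot\alpha^2+\frac\alpha\lambda S+\frac{\alpha^2}\lambda\cdot\frac{\alpha^2}{x^2}\lesssim\alpha^3+\frac{\alpha S}\lambda.$$
The term $\alpha^3$ is negligible by \eqref{eq:Plow}. So in both cases
\begin{equation}\label{eq:P2}
P\lesssim\alpha^2S/\Delta.
\end{equation}
Multiplying \eqref{eq:P2} by the square of \eqref{eq:P1} yields $P^3\lesssim\Delta\tau^2S^3\le S^4$. With \eqref{eq:Plow} this gives $x^{12}S^2\lesssim\alpha^9$, and then \eqref{eq:S} gives $x^{24}\lesssim\alpha^9$. But $x^{24}=\alpha^{9+24\delta}$, a contradiction.
\end{proof}

\section{Going below the square root}\label{sec:upper}

Every graph containing neither $K_4$ nor $H_7$ as a subgraph satisfies $\alpha_7\ge3$ \cite[Lemma 3.6]{BS}. So to prove Theorem~\ref{thm:upper} it is enough to avoid these two graphs. We first find a small graph $X$ which avoids them and whose average degree is polynomially larger than its independence number. Its independence number is still far above $|X|^{1/2}$. We then turn the gap between its degree and its independence number into a gain over the square root.

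\subsection{A graph on the sphere}

The small graph is a discretised Borsuk graph, of the kind analysed in \cite{FLS}. We use Schmidt's isodiametric inequality (see \cite{BoS}): a measurable subset of a sphere with angular diameter at most $\theta<\pi$ has at most the measure of a cap of angular radius $\theta/2$. We also use the standard fact that, on the unit sphere of $\mathbb R^D$, a cap of fixed angular radius $\theta<\pi/2$ has normalised measure $(\sin\theta)^{D+o(D)}$.

Throughout the section $\eta=1/400$ and $q=1000^D$, where $D$ is a large integer.

\begin{lem}\label{lem:gadget}
There is a graph $X_0$ on at most $q$ vertices, with a reflexive and symmetric relation of \emph{closeness} on its vertices, such that
\begin{enumerate}[label=\textup{(X\arabic*)},nosep]
\item any two common neighbours of the ends of an edge are close;
\item the vertices close to any given vertex form an independent set;
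\item the average degree is at least $q^\eta$ times the independence number.
\end{enumerate}
\end{lem}

\begin{proof}
A maximal $\frac1{400}$-separated subset of the unit sphere of $\mathbb R^D$ has at most $801^D$ points, and its Voronoi cells have Euclidean diameter at most $\frac1{200}$. Cut each cell into pieces of measure exactly $1/q$, discarding a remainder of measure less than $1/q$. In total we discard measure at most $0.801^D$. The pieces are the vertices of $X_0$, and we fix a representative point in each. Two pieces are adjacent if they contain points with inner product at most $-0.48$. They are close if their representatives are at distance at most $0.85$.

Representatives of adjacent pieces have inner product at most $-0.47$, so their distance is at least $\sqrt{2.94}>1.7$. This gives (X2). If $u,v,w$ represent a triangle, then $\|u+v+w\|^2\le3-6\cdot0.47=0.18$. If $u,v,w'$ represent a triangle too, then $\|w-w'\|\le2\sqrt{0.18}<0.85$. This gives (X1).

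The points having inner product at most $-0.48$ with a given point form a cap of measure $0.7696^{D/2+o(D)}$, which is much more than we discarded. So all degrees are at least $q\cdot0.7696^{D/2+o(D)}$. The union of an independent set of pieces has angular diameter at most $\theta=\arccos(-0.48)$, and $\sin^2(\theta/2)=0.74$. So $\alpha(X_0)\le q\cdot0.74^{D/2+o(D)}$. The ratio of the two bounds is $1.04^{D/2+o(D)}>1.019^D>q^\eta$.
\end{proof}

Let $X$ be the blow-up of $X_0$ in which every vertex becomes an independent \emph{class} of size $q$. Two vertices of $X$ are close if their classes are. Then (X1)--(X3) hold for $X$. Note that by (X2) close vertices are never adjacent. Let $s\le q^2$ be the order of $X$, let $d$ be its average degree, and let $\beta=\alpha(X)=q\alpha(X_0)$.

\subsection{The construction}

Set
$$M=q^{20},\qquad b=\lfloor q^\eta\rfloor,\qquad n=bM,\qquad\eps=q^{-\eta/10},\qquad t=\eps\sqrt M/d,\qquad a=\lceil\sqrt M/\eps^2\rceil.$$
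Then $s\le t\le q^{10}$. By (X3) we have $b\beta\le d$, and so
\begin{equation}\label{eq:key}
tb\beta\le\eps\sqrt M\le\eps^3a.
\end{equation}

Take a set $V$ of $n$ \emph{vertices} and disjoint sets $Y_1,Y_2$ of $M$ \emph{blobs} each. The blobs in $Y_i$ have \emph{colour} $i$. Let $\pi_i:V\to Y_i$ be independent uniformly random maps. Independently, for $i=1,2$, select each injection $\phi:V(X)\to Y_i$ with probability
$$p=\frac{tM/s}{M(M-1)\cdots(M-s+1)}.$$
The selected injections are called \emph{copies} (of colour $i$), and $\Omega$ is the set of all copies. The expected number of copies containing a given blob is $t$.

Let $\phi$ have colour $i$. Two blobs are \emph{$\phi$-adjacent}, or \emph{$\phi$-close}, if they are the images under $\phi$ of adjacent, or close, vertices of $X$. We use the same words for $u,v\in V$ when they apply to $\pi_i(u),\pi_i(v)$. A vertex $u$ \emph{lies over} $\phi$ if $\pi_i(u)$ is in the image of $\phi$.

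The \emph{incidence graph} $J=J(\Omega)$ has \emph{nodes} $V\cup Y_1\cup Y_2\cup\Omega$. Each vertex $u$ is joined to $\pi_1(u)$ and $\pi_2(u)$, and each copy is joined to the blobs in its image. A \emph{short step} is either a single blob, or a path $y,\phi,y'$ in which $y,y'$ are $\phi$-close. A \emph{connection} between distinct $u,v\in V$ is a path in $J$, without repeated nodes, of one of the following types.
\begin{enumerate}[label=(\Alph*),nosep]
\item $u,y,v$ or $u,y,\phi,y',v$. Its \emph{centre} is $y$ or $\phi$, respectively.
\item $u,y,\phi,y',\phi',y'',v$, where $y,y'$ are $\phi$-adjacent or $\phi$-close, and $y',y''$ are $\phi'$-adjacent or $\phi'$-close. Its centre is $y'$.
\item $u,\sigma,z,\sigma',v$, where $z\in V$ and $\sigma,\sigma'$ are short steps. Its centre is $z$.
\end{enumerate}
In (C) the two steps have different colours, since $z$ has only one neighbour of each colour.

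We now define a graph $G=G(\Omega)$ on $V$. Join $u$ and $v$ if they are $\phi$-adjacent for some $\phi\in\Omega$, and the resulting path $u,y,\phi,y',v$ is the \emph{only} connection between them. We say that $\phi$, which is then unique, \emph{carries} the edge $uv$.

\begin{lem}\label{lem:free}
$G$ contains neither $K_4$ nor $H_7$.
\end{lem}

\begin{proof}
We first show that the three edges of any triangle have the same carrier. Two of them, say $uz$ and $zv$, have carriers $\phi,\phi'$ of the same colour $i$. We have $\pi_i(u)\ne\pi_i(v)$, or else $u,v$ would have a second connection, of type (A). Also $\phi=\phi'$, or else they would have one of type (B). Now $u,\pi_i(u),\phi,\pi_i(v),v$ is a connection, so $\phi$ carries $uv$.

It follows from (X1) that any two common neighbours of the ends of an edge carried by $\phi$ are $\phi$-close. In a $K_4$ they would also be $\phi$-adjacent, which is impossible.

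A copy of $H_7$ would give distinct vertices $v,w,w'$ and copies $\phi,\phi'$ such that $v,w$ are $\phi$-close, $v,w'$ are $\phi'$-close and $ww'$ is an edge. If $\phi,\phi'$ have different colours, then $w,w'$ have a connection of type (C) with centre $v$, a contradiction. So let both have colour $i$. As $ww'$ is an edge, $\pi_i(w)\ne\pi_i(w')$. If $\pi_i(v)$ equals one of these two blobs, we may take $\phi=\phi'$, because closeness is reflexive. Otherwise $\phi=\phi'$ is forced, as $w,w'$ have no connection of type (B). So $w,w'$ both lie over $\phi$, and hence $\phi$ carries $ww'$. Since both are $\phi$-close to $v$, this contradicts (X2).
\end{proof}

\subsection{Properties of the incidence graph}

Put $K=600/\eta$, so that $\eps^K=M^{-3}$, and let $C=8K$ and $h=100C^3$. These are absolute constants. For a set $R$ of nodes, an \emph{$R$-route} is either a connection with both ends in $R$, or a path or cycle in $J$ of length at most $8$ which starts and ends in $R$ and has at most one copy among its internal nodes. Property (P2) below also appears in \cite{CJMPS}, in a slightly different form.

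\begin{lem}\label{lem:typical}
With probability $1-o(1)$ the following hold.
\begin{enumerate}[label=\textup{(P\arabic*)},nosep]
\item In $J$, every blob is joined to at most $2b$ vertices and at most $2t$ copies.
\item Every set of $10a$ vertices has a subset of size $a$ on which $\pi_1$ or $\pi_2$ is injective.
\item For every set $R$ of at most $2h$ nodes, at most $C|R|$ nodes lie on $R$-routes.
\end{enumerate}
\end{lem}

\begin{proof}
Chernoff's inequality gives (P1), as $b$ and $t$ are at least fixed positive powers of $M$. If (P2) fails, then some $10a$ vertices have both images inside sets of size $a$. This has probability at most
$$\binom n{10a}M^{2a}(a/M)^{20a}\le\big(baM^{-4/5}\big)^{10a}=o(1).$$

For (P3), start with the nodes of $R$ and add the $R$-routes one at a time. The new edges of each route split into \emph{ears}, that is, paths or cycles whose ends are already present and whose internal nodes are new. An ear adds at most $7$ nodes. So if (P3) fails for $R$, then $J$ has a subgraph built from $R$ by adding exactly $K|R|$ ears. There are $O(1)$ possible shapes for this subgraph, and we bound the expected number of subgraphs of each shape.

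Label each edge between a copy $\phi$ and a blob $y$ by $\phi^{-1}(y)$. For bounded $\ell$, the expected number of copies taking prescribed values at $\ell$ given vertices of $X$ is $O((tM/s)M^{-\ell})$. So, once the labels are fixed, the expectation is bounded by a product with a factor $O(M)$ for each blob, $bM$ for each vertex, $O(tM/s)$ for each copy and $1/M$ for each edge. Each node of $R$ contributes $O(M^2)$. An ear has one more edge than it has internal nodes. If $i$ of these nodes are vertices and $j$ are copies, and the ear has $\Lambda$ possible labellings, then in total it contributes
$$O\big(M^{-1}b^i(t/s)^j\Lambda\big).$$

We claim that this is always $O(\eps^2)$. If $j\le1$, then $i\le4$ and $\Lambda\le s^4$, so the contribution is $O(b^4ts^3/M)=O(q^{-3})$. If $j=2$, then the ear is a part of a connection of type (B) or (C), with both copies internal. The graph $X$ has $sd$ ordered adjacent pairs and, by (X2), at most $s\beta\le sd$ ordered close pairs. For type (B) we have $i=0$ and $\Lambda\le(2sd)^2$, giving $O(t^2d^2/M)=O(\eps^2)$. For type (C) we have $i=1$ and $\Lambda\le(s\beta)^2$, giving $O(bt^2\beta^2/M)=O(\eps^2)$ by \eqref{eq:key}.

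The expectation is therefore $O\big((M^2\eps^{2K})^{|R|}\big)=o(1)$.
\end{proof}

The next lemma says that enough edges survive over every copy for it to keep, up to a constant factor, the independence number of a blow-up of $X$.

\begin{lem}\label{lem:onecopy}
If \textup{(P1)} and \textup{(P3)} hold, then every independent set of $G$ has $O(b\beta)$ vertices over any copy $\psi$.
\end{lem}

\begin{proof}
Say $\psi$ has colour $1$. Let $I$ be an independent set lying over $\psi$ on which $\pi_1$ is injective. By (P1) it suffices to show that $|I|\le(h+1)\beta$. Each $u\in I$ corresponds to the class of $X$ containing $\psi^{-1}(\pi_1(u))$. If the classes receiving at least $h$ vertices of $I$ are independent in $X_0$, then $|I|\le\beta+hq\le(h+1)\beta$. So suppose that there are sets $A,A'\subseteq I$ of size $h$ corresponding to two adjacent classes. Each pair $(u,v)\in A\times A'$ is $\psi$-adjacent but is not an edge, so it has a second connection $P_{uv}$.

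By (P3), at most $C$ blobs lie on $\{\psi\}$-routes. Delete from $A$ and $A'$ the vertices which $\pi_1$ sends to these blobs. We claim that for the remaining pairs $P_{uv}$ avoids $\psi$. Otherwise it has type (B) or (C), and by symmetry we may assume that it begins $u,\pi_1(u),\psi,y$. In type (B) it continues $\phi',\pi_1(v),v$, and we get the cycle $\psi,y,\phi',\pi_1(v),\psi$. In type (C) it continues $z,\sigma',v$, where $\sigma'$ has colour $2$. Here $y\ne\pi_1(v)$, since $y$ is $\psi$-close to $\pi_1(u)$, and we get the cycle $\psi,y,z,\sigma',v,\pi_1(v),\psi$. Both cycles are $\{\psi\}$-routes through $\pi_1(v)$, which proves the claim.

Let $\xi$ be the centre of $P_{uv}$. Follow $P_{uv}$ from $\xi$ to $u$ and then step to $\pi_1(u)$, stopping early if $\pi_1(u)$ is met on the way. Finally step to $\psi$. This is a $\{\xi,\psi\}$-route containing $\pi_1(u)$, and in the same way there is one containing $\pi_1(v)$. By (P3), each node $\xi$ is thus the centre of $P_{uv}$ for at most $(2C)^2$ remaining pairs. So there are at least $(h-C)^2/(4C^2)>2Ch$ different centres. All of them lie on $(A\cup A')$-routes, contradicting (P3).
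\end{proof}

Call a pair of distinct vertices \emph{open} if it has no connection.

\begin{lem}\label{lem:open}
If \textup{(P1)} and \textup{(P3)} hold, then every independent set $I$ of size $a$ has the following properties.
\begin{enumerate}[label=\textup{(I\arabic*)},nosep]
\item For each blob $y$, at most $\eps^2a$ vertices of $I$ lie over copies containing $y$.
\item $I$ contains at least $a^2/h^2$ open pairs.
\end{enumerate}
\end{lem}

\begin{proof}
By (P1), Lemma~\ref{lem:onecopy} and \eqref{eq:key}, the number of vertices in (I1) is $O(tb\beta)=O(\eps^3a)$.

For a node $\xi$, let $I_\xi$ be the set of vertices of $I$ which are ends of connections with centre $\xi$. Type (A) contributes at most $2bs$ vertices to $I_\xi$. Type (B) contributes $O(tb\beta)$, as we have just seen. Type (C) contributes at most $2(2t\beta+1)\cdot2b$, by (P1) and (X2). Hence $|I_\xi|=O(\eps^3a)$.

Sample $h$ vertices of $I$ uniformly and independently. By (P1) there are at most $M^2$ nodes, so the probability that some $I_\xi$ contains $C$ of the samples is $O(M^2\eps^{3C})=o(1)$. Thus with probability $1-o(1)$ we get a set $R$ of $h$ distinct vertices with $|R\cap I_\xi|<C$ for all $\xi$. Such a set contains an open pair. Indeed, otherwise the connections between its vertices would have at least $h(h-1)/C^2>Ch$ different centres, contrary to (P3). So if $I$ has $N$ open pairs, then $\binom h2\cdot2N/a^2\ge1-o(1)$, which gives (I2).
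\end{proof}

\subsection{The independence number}

It remains to show that a set with many open pairs is very unlikely to be independent. The difficulty is that a copy which creates one edge may destroy others. We deal with this by a switching argument: to every outcome in which $I$ is independent we can add, in very many ways, copies which do not interfere with each other.

\begin{lem}\label{lem:switch}
Fix $\pi_1,\pi_2$ so that every blob is joined to at most $2b$ vertices, and fix a set $I$ of $a$ vertices on which $\pi_1$ is injective. Let $\mathcal E$ be the set of outcomes $\Omega$ for which \textup{(P1)} holds and $I$ is an independent set satisfying \textup{(I1)} and \textup{(I2)}. Then $\P(\mathcal E)\le n^{-2a}$.
\end{lem}

\begin{proof}
Let $\ell=a\lceil\log n\rceil$ and $\Delta=\lceil\log^2n\rceil$, and take $\Omega\in\mathcal E$.

First choose a sequence $e_1,\dots,e_\ell$ of distinct open pairs in $I$. We require that they form a triangle-free graph $\Gamma$ of maximum degree at most $\Delta$, in which no two neighbours of a vertex lie over a common copy from $\Omega$. By (I1), at each step these requirements exclude at most
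$$\ell+\frac{2\ell}\Delta\,a+a\Delta(\Delta+\eps^2a)=o(a^2)$$
pairs. So by (I2) there are at least $a^2/(2h^2)$ choices for each $e_i$.

Next, for each $i$ choose an injection $\phi_i:V(X)\to Y_1$ which makes the ends of $e_i$ $\phi_i$-adjacent. Note that $\phi_i\notin\Omega$, as $e_i$ is open. Call the other $s-2$ blobs of $\phi_i$ \emph{free}. We require that all free blobs, over all $i$, are distinct and lie outside $\pi_1(I)$, and also that
\begin{itemize}
\item[$(*)$] no path in $J(\Omega)$ of length at most $5$ with at most one copy joins a free blob of $\phi_i$ to a $\Gamma$-neighbour of an end of $e_i$.
\end{itemize}
By (P1), each free blob has to avoid at most $a+\ell s+O(\Delta bts)\le q^{13}$ blobs. So there are at least $sd(M-q^{13})^{s-2}\ge sdM^{s-2}/2$ choices for each $\phi_i$. Put $\Omega'=\Omega\cup\{\phi_1,\dots,\phi_\ell\}$.

We claim that each $e_i$ is an edge of $G(\Omega')$ carried by $\phi_i$. Let $uv\in\Gamma$ and consider any connection between $u$ and $v$ in $J(\Omega')$. It uses a new copy, because $uv$ was open. Every copy on a connection is two steps from one of its ends, so we may assume that it begins $u,\pi_1(u),\phi_j,y$. Then $e_j=uv'$ for some $v'$, and $y$ is either $\pi_1(v')$ or free.
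\begin{itemize}[nosep]
\item In type (A) we have $y=\pi_1(v)$. So $e_j=uv$, and this is the intended connection.
\item In type (B) the path continues $\phi',\pi_1(v),v$. If $y$ is free, then $\phi'\in\Omega$, which violates $(*)$. Otherwise $v,v'$ are distinct $\Gamma$-neighbours of $u$ lying over $\phi'$. We excluded this for $\phi'\in\Omega$, and for new $\phi'$ it would give a triangle in $\Gamma$.
\item In type (C) the blob $y$ is $\phi_j$-close to $\pi_1(u)$, so it is free. The second step has colour $2$, so the path from $y$ to $v$ lies in $J(\Omega)$. This violates $(*)$.
\end{itemize}
This proves the claim.

No copy from $\Omega$ carries an edge of $G(\Omega')$ inside $I$, as that edge would already be present in $G(\Omega)$. Hence $\phi_1,\dots,\phi_\ell$ are exactly the carriers of the edges of $G(\Omega')$ inside $I$. So $\Omega'$ determines $\Omega$, and it arises from at most $\ell!$ sequences of choices. Moreover, $\P(\Omega')\ge p^\ell\,\P(\Omega)$ and $p\cdot sdM^{s-2}/2\ge td/(2M)=\eps/(2\sqrt M)$. Summing over all $\Omega'$ obtained from $\mathcal E$, we get
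$$1\ge\frac{\P(\mathcal E)}{\ell!}\Big(\frac{a^2}{2h^2}\cdot\frac\eps{2\sqrt M}\Big)^\ell\ge\P(\mathcal E)\Big(\frac1{4h^2\eps\lceil\log n\rceil}\Big)^\ell\ge\P(\mathcal E)\,e^{2\ell}\ge\P(\mathcal E)\,n^{2a},$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose that (P1)--(P3) hold and $\alpha(G)\ge10a$. By (P2) there is an independent set of size $a$ on which $\pi_1$ or $\pi_2$ is injective, and by Lemma~\ref{lem:open} it satisfies (I1) and (I2). Lemma~\ref{lem:switch} applies to either colour, so this has probability at most $2n^an^{-2a}=o(1)$. By Lemmas~\ref{lem:free} and~\ref{lem:typical}, some outcome therefore gives a graph with $\alpha_7(G)\ge3$ and
$$\alpha(G)<10a=O(q^{10+\eta/5}),\qquad\text{where }n=\Theta(q^{20+\eta}).$$
We have $\frac{10+\eta/5}{20+\eta}<\frac12-3\cdot10^{-5}$. Consecutive values of $D$ give values of $n$ with bounded ratio, so passing to induced subgraphs proves the theorem for all large $n$.
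\end{proof}

\section{Concluding remarks and open problems}\label{sec:conc}

Both conjectures of Erd\H{o}s and Hajnal on $f(n,7,3)$ are now known to hold, but the correct exponent remains open. Buci\'c and Sudakov named $3/7$ as the natural limit of their approach, and we do not reach it. If the graph spanned by $L$ in Section~\ref{sec:lower} were regular and equal to its core, then the count of pairs alone would give this exponent. Our loss comes from vertices of unusually large degree.

\begin{qn}
Is $f(n,7,3)\ge n^{3/7-o(1)}$?
\end{qn}

For larger $k$ we worked inside the common neighbourhood of one $K_{k-3}$ and made little use of the freedom in choosing it. It would be interesting to know whether the gain can grow with $k$.

\begin{qn}
Are there constants $\gamma_k\to0$ such that $f(n,2k-1,3)=\Omega(n^{1/(k-2+\gamma_k)})$?
\end{qn}

The table below compares the exponents of $n$, ignoring $o(1)$ terms.

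\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c}
 & previously & this paper\\ \hline
lower bound, $k\ge5$ and $m\le(k-\frac12)(r-1)$ & $1/(k-3/2)$ & $1/(k-13/8)$\\
lower bound, $k=4$ and $m\le\frac72(r-1)$ & $5/12$ & $8/19$\\
upper bound, $(m,r)=(7,3)$ & $1/2$ & $1/2-10^{-5}$
\end{tabular}
\end{center}

\end{document}
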